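# On the Vlasov–Maxwell Limit of Quantum Electrodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a gas of Dirac fermions at positive density, coupled to the quantized electromagnetic field. The theory is regularized on a lattice of spacing $a$, measured in Compton wavelengths, and the charge $\varepsilon$ is small. We show that on lengths and times of order $1/\varepsilon$ the gas obeys the relativistic Vlasov–Maxwell equations, provided $a\to0$ and $\varepsilon\le a^\beta$ for a fixed $\beta$. The lattice spacing is then much smaller than the distance between particles, and the limiting equations contain no cutoff.

The result holds for large data, at zero and at positive temperature, for as long as the classical solution is regular. The proof controls a weighted count of the particles, holes and photons that deviate from that solution.

## 1 Introduction

Our aim is to derive the basic equations of a collisionless plasma from quantum electrodynamics, without replacing the particles by overlapping charge clouds.

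We set $\hbar$, the speed of light and the fermion mass equal to one. For convenience the charge $\varepsilon$ and the lattice spacing $a$ are negative powers of $2$. Let
$$\Lambda=a\mathbb Z^3/\varepsilon^{-1}\mathbb Z^3,\qquad \mathbb T=\mathbb R^3/\mathbb Z^3,\qquad \mathbb B=[-\pi/a,\pi/a)^3,$$
where $\mathbb B$ is regarded as a torus. Functions on $\mathbb T$ are evaluated on $\Lambda$ at $X=\varepsilon x$.

The component $w_j(x)$ of a vector field belongs to the link from $x$ to $x+ae_j$, so $\int_\gamma w$ is defined for lattice paths $\gamma$. We write $(w,w')=a^3\sum_xw(x)\cdot w'(x)$ and $\|w\|_\Lambda^2=(w,w)$, also for operator valued fields. Superscripts $\pm$ indicate forward and backward differences.

The Hilbert space is $L^2(\{A:\operatorname{div}^-A=0\})$ tensored with the fermionic Fock space over $\ell^2(\Lambda;\mathbb C^4)$, whose annihilation operators are $c_x$. The field $F=(E,B)$ consists of $B=\operatorname{curl}^+A$ and $E=E^\perp+E^\parallel$. Here $E^\perp$ is divergence free, and $(w,E^\perp)$ is $i$ times the derivative in the divergence free direction $w$. The gradient field $E^\parallel$ is fixed by Gauss' law
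$$\operatorname{div}^-E=\varepsilon(\rho-\bar\rho),\qquad \rho(x)=a^{-3}(c_x^*c_x-2).\tag{1.1}$$
The spatial mean $\bar\rho$ represents a neutralizing background.

Put $U_\gamma=\exp(-i\varepsilon\int_\gamma A)$. For $y\in a\mathbb Z^3$ let $U_{x,y}$ be the mean of $U_\gamma$ over the two paths from $x$ to $x+y$ that follow the axes in the orders $1,2,3$ and $3,2,1$. A matrix symbol $u(X,p)=\sum_y\hat u(X,y)e^{iy\cdot p}$ on $\mathbb T\times\mathbb B$ defines the gauge invariant Wigner observable
$$W(u)=\varepsilon^3\sum_{x\in\Lambda}\sum_{y\in a\mathbb Z^3}U_{x,y}\,c_x^*\,\hat u(\varepsilon x+\varepsilon y/2,y)\,c_{x+y}.\tag{1.2}$$
The Hamiltonian, a noncompact version of those in [KS], and the evolution of a density matrix are
$$H=\varepsilon^{-3}W(D)+\tfrac12\|F\|_\Lambda^2,\qquad \Gamma_t=e^{-itH/\varepsilon}\Gamma_0e^{itH/\varepsilon}.\tag{1.3}$$
We use the Dirac operator of Wilson type
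$$D(p)=\sum_{j=1}^3\tau_j\frac{\sin ap_j}{a}+\tau_4\Big(1+\sum_{j=1}^3\frac{(1-\cos ap_j)^2}{a^2}\Big)^{1/2},$$
where $\tau_1,\dots,\tau_4$ are the Hermitian Dirac matrices. It has no doublers, and
$$D(p)^2=\langle p\rangle_a^2:=1+\omega(p)^2,\qquad \omega(k)^2=a^{-2}\sum_j|e^{iak_j}-1|^2.$$
The function $\omega$ is the photon frequency on the lattice.

Let $\langle p\rangle=\sqrt{1+p^2}$, $v=p/\langle p\rangle$ and $d\mu=2(2\pi)^{-3}d^3p$. We shall show that the distributions $f_s(t,X,p)$ of particles ($s=+$) and antiparticles ($s=-$), and the macroscopic field $\mathcal F=(\mathcal E,\mathcal B)$, obey
$$\begin{gathered}\mathcal D_sf_s:=\big(\partial_t+v\cdot\nabla_X+s(\mathcal E+v\times\mathcal B)\cdot\nabla_p\big)f_s=0,\\ \partial_t\mathcal E=\operatorname{curl}\mathcal B-j,\quad \partial_t\mathcal B=-\operatorname{curl}\mathcal E,\quad \operatorname{div}\mathcal E=\varrho-{\textstyle\int_{\mathbb T}}\varrho,\quad\operatorname{div}\mathcal B=0,\end{gathered}\tag{1.4}$$
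where $(\varrho,j)=\sum_ss\int(1,v)f_s\,d\mu$. The precise statement is Theorem 4.3.

The field at the position of a particle is far from $\mathcal F$, since its vacuum fluctuations are of size $a^{-2}$. The parts of the coupling behave as follows.

| long waves | short longitudinal waves | short transverse waves | pair creation |
|---|---|---|---|
| mean field | small | oscillate | oscillates |

The second entry comes from Gauss' law. The third holds because particles are slower than light, and the fourth because a single photon cannot produce a pair.

Formal derivations of (1.4) from field theory are standard [VGE, BI]. The rigorous derivations known to us use extended charges. Golse [G] treats classical charges of fixed macroscopic radius, following [EKR]. Lazarovici [La] lets the radius of $N$ classical charges shrink like $N^{-\delta}$, $\delta<1/12$. Leopold [Le], building on [LS], starts from nonrelativistic quantum electrodynamics and obtains equations with a fixed form factor. In all these works each charge overlaps a diverging number of others. The recent paper [CS] concerns an external magnetic field. In our setting $N\sim\varepsilon^{-3}$, and the macroscopic cutoff length $aN^{-1/3}$ can be smaller than the particle distance by a power of $N$. The matter is relativistic and the Dirac sea is included.

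The strategy comes from Pickl's derivation of the Gross–Pitaevskii equation [P]. There one counts bad particles by weighted projectors, uses energy conservation for the unbounded terms, and applies Gronwall's lemma. Terms that the count cannot control are cancelled by the derivative of a small correction. Related counts for fermions and photons appear in [BPS, PP, LP].

Our weight measures the distance of a mode from the moving Fermi surface, as in the energy–Casimir method [HMRW]. At positive temperature the count becomes a relative entropy in the sense of Yau [Y]. Our correction is an operator version of the nonresonance used in [GS, BGP] and of the band decoupling in [PST].

## 2 Definition of the Projectors

Let $\ell=a^{-m}$ and $\kappa=\ell^{-2}$. The integer $m\ge1$ and the exponent $\beta\ge2m+1$ will be fixed in Section 4.1, and we always assume $\varepsilon\le a^\beta$. Divide $\Lambda$ into cubes $Q$ of side $\ell$ with corners $x_Q$. Put $X_Q=\varepsilon x_Q$, and let $\operatorname{av}_Q$ be the average over the cubes.

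Fix a smooth radial function $0\le\chi\le1$ that equals $1$ on the unit ball and vanishes outside the ball of radius $2$. Put $\chi_\kappa(k)=\chi(k/\kappa)$. Let $P_\pm(p)$ be the spectral projectors of $D(p)$, and let $v_a=\nabla_p\langle p\rangle_a$.

**Definition 2.1.**

(a) For $x\in Q$ let $\gamma(x)$ be the path from $x_Q$ to $x$ in the order $1,2,3$. For $p\in\mathbb B\cap(2\pi/\ell)\mathbb Z^3$ put
$$\tilde c_x=U_{\gamma(x)}c_x,\qquad \tilde c_{Q,p}=(a/\ell)^{3/2}\sum_{x\in Q}e^{-ip\cdot x}\tilde c_x.$$

(b) Choose orthonormal bases of the ranges of $P_\pm(p)$. A *mode* is a label $\xi=(Q,p,s,\nu)$ with $\nu\in\{1,2\}$. For $s=+$, let $n_\xi$ be the number operator of the component of $\tilde c_{Q,p}$ along the $\nu$th basis vector for $P_+(p)$. For $s=-$, let $1-n_\xi$ be the corresponding operator for $\tilde c_{Q,-p}$ and $P_-(-p)$. The $n_\xi$ are commuting orthogonal projectors.

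(c) For a pair $u=(u_+,u_-)$ of scalar symbols put $u(\xi)=u_s(X_Q,p)$ and
$$u^\sharp(X,p)=u_+(X,p)P_+(p)-u_-(X,-p)P_-(p),\qquad N(u)=W(u^\sharp)+\int_{\mathbb T\times\mathbb B}u_-\,dX\,d\mu.$$
The constant removes the contribution of the Dirac sea.

(d) $F_Q$ is the mean of $\chi_\kappa(-i\nabla)F$ over $Q$.

**Notation 2.2.** Constants $C,c>0$ never depend on $a$ or $\varepsilon$. Exponents $K$ are absolute, while exponents $K'$ may depend on $m$. A smooth periodic symbol is *tame* if each derivative is bounded by $Ca^{-K}$, with $C,K$ depending on the order. It is *$m$-tame* if this holds with $K'$. The Fourier coefficients then obey bounds of the same form in every polynomially weighted $\ell^1$ norm.

Consider the estimate
$$|\langle\Psi,R\Psi\rangle|\le C\eta\,\langle\Psi,(1+\varepsilon^3\|F\|_\Lambda^2)\Psi\rangle.\tag{2.1}$$
We write $R=\mathcal O(\varepsilon^n)$ if it holds with $\eta=a^{-K'}\varepsilon^n$. We write $R\approx0$ if it holds with $\eta=a^{-K}\ell^{-1}+a^{-K'}\varepsilon$.

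We shall often use Stokes' theorem in the following form. If two paths of at most $n$ links have the same endpoints in $a\mathbb Z^3$, then
$$U_\gamma=e^{-i\varepsilon\phi}U_{\gamma'}.\tag{2.2}$$
The flux $\phi$ is a sum of at most $Cn^2$ terms $\pm a^2B_j(z)$, with $z$ within distance $Cna$ of the starting point. We choose these sums covariantly under translations.

**Lemma 2.3.**

(a) For tame $u$, the operator $R=N(u)-\varepsilon^3\sum_\xi u(\xi)n_\xi$ satisfies $R\approx0$ and $R^*R\approx0$.

(b) The Hilbert space is the tensor product of the Fock space of the $\tilde c_x$ and the space of a divergence free canonical pair $(A,\tilde E)$. Moreover $\varepsilon^3\|\tilde E-E^\perp\|_\Lambda^2\le Ca^{-K'}\varepsilon^2$.

(c) For smooth $\psi:\mathbb T\to\mathbb R^6$, the operator $R=\varepsilon^3(\psi,F)-\operatorname{av}_Q\psi(X_Q)\cdot F_Q$ satisfies $R\approx0$ and $R^*R\approx0$. If $\psi_Q$ is defined like $F_Q$, then $\operatorname{av}_Q|\psi_Q-\psi(X_Q)|^2\le Ca^{-K'}\varepsilon^2$.

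*Proof.* (a) We change (1.2) in four steps.

1. Discard the terms for which $x+y$ leaves the cube of $x$. For given $y$ they form a fraction at most $C|y|/\ell$, so the error has norm at most $Ca^{-K}/\ell$.
2. Replace the slow variable by $X_Q$. This costs $Ca^{-K}\varepsilon\ell$.
3. Replace $U_{x,y}c_x^*c_{x+y}$ by $\tilde c_x^*\tilde c_{x+y}$. By (2.2), at fixed $A$ the error has norm at most $Ca^{-K'}\varepsilon\cdot\varepsilon^{3/2}\|B\|_\Lambda$.
4. Restore the discarded terms, with $x+y$ taken periodically in $Q$. This costs $Ca^{-K}/\ell$.

The result is
$$\varepsilon^3\sum_{Q,p}\tilde c_{Q,p}^*u^\sharp(X_Q,p)\tilde c_{Q,p}=\varepsilon^3\sum_\xi u(\xi)n_\xi-\varepsilon^3\sum_{\xi:\,s=-}u(\xi).$$
The last sum is a Riemann sum for the constant in $N(u)$, with error $Ca^{-K}(\ell^{-1}+\varepsilon\ell)$. All errors commute with $A$ and were estimated in norm at fixed $A$. Once $m$ and $\beta$ are large enough that their coefficients are at most $C$, this also bounds $R^*R$.

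(b) Let $\mathcal U=\exp(-i\varepsilon\sum_xc_x^*c_x\int_{\gamma(x)}A)$. Then $\tilde c_x=\mathcal U^*c_x\mathcal U$, and we put $\tilde E=\mathcal U^*E^\perp\mathcal U$. For divergence free $w$,
$$(w,\tilde E-E^\perp)=\varepsilon\sum_xc_x^*c_x\int_{\gamma(x)}w.$$
Each link lies on at most $(\ell/a)^3$ of these paths. Thus $\tilde E-E^\perp$ is the orthogonal projection of a field whose components commute and are bounded by $Ca^{-K'}\varepsilon$.

(c) Let $\psi'$ equal $\psi(X_Q)$ on $Q$. Then $R=\varepsilon^3(\psi-\chi_\kappa(-i\nabla)\psi',F)$. All claims follow from $|\psi-\psi'|\le C\varepsilon\ell$ and $\varepsilon^{3/2}\|(1-\chi_\kappa(-i\nabla))\psi\|_\Lambda\le C\varepsilon/\kappa$. $\square$

## 3 The Classical Computation

For a temperature $\theta>0$ put
$$\Phi(h)=(1+e^{h/\theta})^{-1},\qquad \Pi(h)=\theta\ln(1+e^{-h/\theta}).$$
For $\theta=0$ put $\Phi(h)=\mathbf 1_{h<0}$ and $\Pi(h)=\max(-h,0)$. In both cases $\Pi'=-\Phi$.

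Consider a solution $f_s=\Phi(h_s)$ of (1.4) with $\mathcal D_sh_s=0$ and $h_s=\langle p\rangle+b_s$, where $b_s$ and its gradient are bounded. Then
$$\mathcal D_sb_s+s\,\mathcal E\cdot v=0.\tag{3.1}$$
For $e,e'\in\mathbb R^3$ the field $e+v\times e'$ is divergence free in $p$, so its integral against $\nabla_p\Pi(h_s)$ vanishes. Therefore
$$\sum_s\int s(e+v\times e')\cdot\nabla_pb_s\;f_s\,d\mu=-e\cdot j.\tag{3.2}$$

The rest of this section is motivation only. Let $\theta=0$, and let $(f+\delta f,\mathcal F+\delta\mathcal F)$ be a second solution whose distributions take values in $[0,1]$. Then $h_s\,\delta f_s=|h_s||\delta f_s|$. Hence
$$\sum_s\iint h_s\,\delta f_s\,d\mu\,dX+\tfrac12\int|\delta\mathcal F|^2dX$$
counts particles outside the Fermi surface and holes inside it with weight $|h_s|$. By energy conservation, (3.1) and (3.2), its formal derivative is
$$\sum_s\iint s(\delta\mathcal E+v\times\delta\mathcal B)\cdot\nabla_pb_s\;\delta f_s\,d\mu\,dX.$$
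For relativistic particles $\nabla_pb_s$ decays like $\langle p\rangle^{-1}$. The Pauli bound $|\delta f_s|\le1$ gives
$$\Big(\int\langle p\rangle^{-1}|\delta f_s|\,d\mu\Big)^2\le C\int|h_s||\delta f_s|\,d\mu.$$
For a filled ball of large radius $R$ both sides grow like $R^4$. The decay is therefore just sufficient for a Gronwall constant that does not depend on the cutoff.

## 4 Derivation of the Vlasov–Maxwell Equations

**Definition 4.1.** Let $\theta\ge0$ and $T<\infty$. The class $\mathcal G_\theta$ consists of the solutions of (1.4) on $[0,T]$ with the following properties.

(a) $\mathcal F$ is smooth and $\int_{\mathbb T}\mathcal B=0$.

(b) $f_s=\Phi(h_s)$ with $\mathcal D_sh_s=0$. At $t=0$ the function $b_s=h_s-\langle p\rangle$ and all its derivatives are bounded, and $|\nabla_pb_s|\le C\langle p\rangle^{-1}$.

(c) If $\theta=0$, then $\nabla_ph_s\ne0$ wherever $h_s=0$.

On $\mathbb T\times\mathbb B$ we put $b_s^a=\chi(ap)b_s$ and $h_s^a=\langle p\rangle_a+b_s^a$. Expectations in $\Gamma_t$ are written $\langle\cdot\rangle_t$, and $S$ is the von Neumann entropy. The free energy of the photons is
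$$\Omega=2\sum_{k\ne0}\theta\ln\big(2\sinh(\omega(k)/2\theta)\big),\qquad k\in\mathbb B\cap2\pi\varepsilon\mathbb Z^3.$$
For $\theta=0$ this means $\Omega=\sum_k\omega(k)$.

**Definition 4.2.** The counting functional is
$$\alpha(t)=\langle N(h^a)\rangle_t+\sum_s\int_{\mathbb T\times\mathbb R^3}\Pi(h_s)\,dX\,d\mu+\varepsilon^3\Big(\tfrac12\langle\|F-\mathcal F\|_\Lambda^2\rangle_t-\Omega-\theta S(\Gamma_t)\Big),$$
with all classical quantities evaluated at time $t$.

**Theorem 4.3.** *There is an absolute constant $\beta$ with the following property. Let $(f,\mathcal F)\in\mathcal G_\theta$ and $\varepsilon\le a^\beta$. Let $\Gamma_0$ be a density matrix with*
$$\varepsilon^3\big\langle\|F\|_\Lambda^2+\varepsilon^2\|A\|_\Lambda^2\big\rangle_0\le C_0a^{-4}.\tag{4.1}$$

*(a) For $0\le t\le T$ we have $-Ca\le\alpha(t)\le C(|\alpha(0)|+a)$.*

*(b) Let $u_\pm\in C_c^\infty(\mathbb T\times\mathbb R^3)$ be real and supported in $|p|<1/a$, and let $\psi\in C^\infty(\mathbb T;\mathbb R^6)$. For $0\le t\le T$,*
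$$\Big\langle\Big(N(u)-\sum_s\iint u_sf_s(t)\,d\mu\,dX\Big)^2\Big\rangle_t+\Big\langle\Big(\varepsilon^3(\psi,F)-\int\psi\cdot\mathcal F(t)\,dX\Big)^2\Big\rangle_t\le C(|\alpha(0)|+a).$$

*(c) If $C_0$ is large enough, there are states that satisfy (4.1) and $|\alpha(0)|\le Ca$. For $\theta=0$ they can be chosen pure.*

*The constant $C$ depends only on $\theta$, $T$, $C_0$, the classical solution and the test functions.*

**Remark 4.4.**

(a) The number $\alpha(0)$ depends on $\Gamma_0$ only through its energy, $\theta S(\Gamma_0)$, and the expectations of $N(b^a)$ and $(\mathcal F,F)$. No quasi-free or product structure is assumed. The bound (4.1) has the size of the vacuum fluctuations.

(b) For $\theta>0$, condition (b) of Definition 4.1 admits all smooth initial distributions with values in $(0,1)$ that equal $\Phi(\langle p\rangle)$ for large $|p|$. They need not be small perturbations, and they need not be stable. For $\theta=0$ the class describes moving Fermi surfaces, and $h_->0$ gives a gas without antiparticles.

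(c) We do not take $a\to0$ at fixed charge, and we do not treat general momentum tails. The particular Wilson term is used in (6.2), where it excludes spurious resonances at the lattice scale.

### 4.1 Preparations for the Proof

The operator $H$ is a nonnegative quadratic Schrödinger operator in finitely many variables, plus a matrix potential that is bounded with all its derivatives. Schwartz functions are therefore preserved by the evolution and are a form core. We compute on them. The time-integrated estimates involve only forms bounded as in (2.1), so they extend to all states satisfying (4.1). Such states have finite entropy.

The operator norm of $W(D)$ is at most $Ca^{-K}$, the energy is conserved, and $i[H,A]=-E^\perp$. Hence
$$\varepsilon^3\big\langle\|F\|_\Lambda^2+\varepsilon^2\|A\|_\Lambda^2\big\rangle_t\le Ca^{-K}\qquad(0\le t\le T).\tag{4.2}$$
Only finitely many estimates $R\approx0$ occur in the proof. We fix first $m$ and then $\beta$ so large that, by (4.2), each of them gives $|\langle R\rangle_t|\le Ca$.

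Put $\bar n_\xi=\Phi(h^a(\xi))$ and
$$r_s=\partial_tb_s^a+v_a\cdot\nabla_Xb_s^a+s(\mathcal E+v_a\times\mathcal B)\cdot\nabla_pb_s^a+s\,\mathcal E\cdot v_a.$$

**Lemma 4.5.** The following bounds hold uniformly on $[0,T]$.

(a) All derivatives of $b_s$ and $b_s^a$ are bounded. Moreover $|\nabla_pb_s^a|\le C\langle p\rangle^{-1}$ and $h_s^a\ge c\langle p\rangle-C$, and $\bar n_\xi\le Ce^{-2c_1\langle p\rangle}$ for some $c_1>0$.

(b) $|v_a-v|+|r_s|\le Ca\langle p\rangle$.

(c) Let the pair $g$ and its first derivatives be bounded. For $X\in X_Q+[0,\varepsilon\ell)^3$,
$$\Big|\ell^{-3}\sum_{\xi\in Q}g(\xi)\bar n_\xi-\sum_s\int(g_sf_s)(X,p)\,d\mu\Big|+\Big|\ell^{-3}\sum_{\xi\in Q}\Pi(h^a(\xi))-\sum_s\int\Pi(h_s(X,p))\,d\mu\Big|\le Ca.$$

*Proof.* (a) The coefficients of (3.1) are bounded with all derivatives, and so is the solution. Differentiating in $p$ gives $|\mathcal D_s\nabla_pb_s|\le C|\nabla_pv|\le C\langle p\rangle^{-1}$. Along a characteristic $\langle p\rangle$ changes by a bounded factor, so the decay of $\nabla_pb_s$ persists. The remaining claims follow from $a\le C\langle p\rangle^{-1}$ and $\langle p\rangle_a\ge\frac2\pi\langle p\rangle$ on $\mathbb B$.

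(b) Taylor's formula gives $|\langle p\rangle_a-\langle p\rangle|\le Ca\langle p\rangle^2$ and the bound on $v_a-v$. For $|p|\le1/a$, compare $r_s$ with (3.1). For larger $p$, use $|r_s|\le C$.

(c) On the cell of $\xi$, with sides $\varepsilon\ell$ in $X$ and $2\pi/\ell$ in $p$,
$$|h_s(X,p)-h^a(\xi)|\le Ca\langle p\rangle^2.\tag{4.3}$$
Together with exponential decay, this proves the bound for $\Pi$. It also proves the bound for $\Phi$ if $\theta>0$. If $\theta=0$, compactness and Definition 4.1(c) give
$$\mu\{p:|h_s(t,X,p)|\le z\}\le Cz\quad\text{for }z\text{ in a bounded interval}.\tag{4.4}$$
Since $\bar n_\xi$ and $f_s$ differ only where $|h_s|\le Ca$, the claim follows. $\square$

## 5 Control of the Excitations

### 5.1 The Functional as a Count

Let $S_Q$ be the Shannon entropy of the joint law of $(n_\xi)_{\xi\in Q}$ in $\Gamma_t$. Put
$$\alpha_Q=\ell^{-3}\Big(\sum_{\xi\in Q}\big[h^a(\xi)\langle n_\xi\rangle_t+\Pi(h^a(\xi))\big]-\theta S_Q\Big),$$
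$$\alpha_1=\operatorname{av}_Q\alpha_Q,\qquad \alpha_2=\operatorname{av}_Q\langle|F_Q-\mathcal F(X_Q)|^2\rangle_t.$$
If $\theta=0$, then $q_\xi=|n_\xi-\bar n_\xi|$ projects onto the states in which $\xi$ is wrongly occupied, and
$$\alpha_Q=\langle M_Q\rangle_t,\qquad M_Q=\ell^{-3}\sum_{\xi\in Q}|h^a(\xi)|\,q_\xi.$$
If $\theta>0$, then $\ell^3\alpha_Q/\theta$ is the relative entropy of this law with respect to independent Bernoulli variables with means $\bar n_\xi$. In both cases $\alpha_Q\ge0$.

**Lemma 5.1.** $\alpha\ge\alpha_1+\frac14\alpha_2-Ca$.

*Proof.* Split $F-\mathcal F=F^<+F^>$ into wave numbers $|k|\le2\kappa$ and $|k|>2\kappa$. Write
$$\tfrac12\|F-\mathcal F\|_\Lambda^2=\tfrac14\|F^<\|_\Lambda^2+\Big(\tfrac14\|F^<\|_\Lambda^2+\tfrac12\|F^>\|_\Lambda^2\Big).$$
The multiplier $\chi_\kappa$ and averaging over cubes are contractions. Lemma 2.3(c) and (4.2) therefore give $\varepsilon^3\langle\|F^<\|_\Lambda^2\rangle_t\ge\alpha_2-Ca$.

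In the bracket we drop the longitudinal and constant components, which contribute nonnegative terms. We then replace $E^\perp$ by $\tilde E$. After multiplication by $\varepsilon^3$ the error is $\mathcal O(\varepsilon)$, by Lemma 2.3(b).

What remains is a sum $H_{\rm osc}$ of shifted harmonic oscillators, two for each $k\ne0$. Their frequency is $\omega(k)/2$ if $|k|\le2\kappa$ and $\omega(k)$ otherwise. Halving a frequency lowers the free energy by
$$\theta\ln\big(2\cosh(\omega/4\theta)\big)\le\omega/4+\theta\ln2.$$
Let $S_{\rm osc}$ be the entropy of the reduced state of these oscillators. The Gibbs variational principle gives
$$\langle H_{\rm osc}\rangle_t-\theta S_{\rm osc}\ge\Omega-C(\kappa/\varepsilon)^3.$$

By (4.2), the three constant modes of $(A,\tilde E)$ have second moments bounded by a power of $1/\varepsilon$. Their entropy is thus at most $C\ln(1/\varepsilon)$. The entropy of the fermionic factor is at most the Shannon entropy in the occupation basis. Subadditivity yields
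$$S(\Gamma_t)\le S_{\rm osc}+\sum_QS_Q+C\ln(1/\varepsilon).$$
Insert these bounds into Definition 4.2, and apply Lemmas 2.3(a) and 4.5(c) to its first two terms. $\square$

### 5.2 Control of the Currents

**Lemma 5.2.** Let $g(\xi)$ be real with $|g(\xi)|\le\langle p\rangle^{-1}$, and let $Y_Q=\ell^{-3}\sum_{\xi\in Q}g(\xi)(n_\xi-\bar n_\xi)$. Then
$$\langle Y_Q^2\rangle_t\le C(\alpha_Q+a^2),\qquad \ell^{-3}\sum_{\xi\in Q}\langle p\rangle\langle n_\xi\rangle_t\le C(1+\alpha_Q).$$

*Proof.* We use the bound
$$\ell^{-3}\sum_{\xi\in Q,\ \langle p\rangle\le R}\langle p\rangle^{-1}\le CR^2\qquad(R>0).\tag{5.1}$$

Let $\theta=0$. Work in a joint eigenspace of the $n_\xi$, and let $z>0$. The modes with $\langle p\rangle|h^a(\xi)|\ge z$ contribute at most $M_Q/z$ to $|Y_Q|$. The other modes contribute at most $C(z+a)$. For $z\le1$ this follows from (4.3) and (4.4). For $z\ge1$ these modes have $\langle p\rangle\le C\sqrt z$, and (5.1) applies.

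Optimizing in $z$ gives the operator inequality $Y_Q^2\le C(M_Q+a^2)$. The second claim holds because $n_\xi=q_\xi$ and $\langle p\rangle\le Ch^a(\xi)$ outside a fixed ball.

Now let $\theta>0$, and let $\mathbb E_0$ refer to the independent Bernoulli variables. For real $x$,
$$\ln\mathbb E_0e^{x(n_\xi-\bar n_\xi)}\le\min\big(|x|,\ \bar n_\xi x^2e^{|x|}\big).$$
Take $x=zg(\xi)$. If $|z|\le c_1\langle p\rangle^2$, the second bound is at most $Cz^2e^{-c_1\langle p\rangle}$. For the other modes use the first bound and (5.1). Summing, we find
$$\ln\mathbb E_0e^{z\ell^3Y_Q}\le C\ell^3z^2\qquad(z\in\mathbb R).$$
Gaussian integration in $z$ gives $\mathbb E_0e^{c\ell^3Y_Q^2}\le2$ for small $c$. Also $\mathbb E_0\exp(c_1\sum_{\xi\in Q}\langle p\rangle n_\xi)\le e^{C\ell^3}$. Both claims now follow from the entropy inequality
$$\langle Z\rangle_t\le\ell^3\alpha_Q/\theta+\ln\mathbb E_0e^Z,$$
which holds for every real function $Z$ of $(n_\xi)_{\xi\in Q}$. $\square$

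## 6 The Short Waves and the Dirac Sea

### 6.1 Microscopic Structure

The derivative of $\alpha$ contains products of a current and the full quantum field. Lemma 5.1 controls only the long waves in such products. We shall show that the rest is a time derivative, up to a small error.

**Definition 6.1.** Let $\sigma(X,p,k)=\sum_{y,z}\hat\sigma(X,y,z)e^{iy\cdot p+iz\cdot k}$ be a row of six matrix symbols. Put
$$V(\sigma)=\varepsilon^3\sum_{x,y,z}U_{x,y}\,c_x^*\hat\sigma(\varepsilon x,y,z)c_{x+y}\cdot F(x+z).$$
Let $\mathsf M(k)$ be the symbol of $(E,B)\mapsto(\operatorname{curl}^-B,-\operatorname{curl}^+E)$, and put
$$\mathcal L\sigma=iD(p+k)\sigma-i\sigma D(p)+\sigma\mathsf M(k).$$
The band diagonal parts of symbols are
$$w^d=\sum_sP_s(p)wP_s(p),\qquad \sigma^d=\sum_sP_s(p+k)\sigma P_s(p).$$
For time dependent operators write $\dot R=\partial_tR+\frac i\varepsilon[H,R]$. Braces denote anticommutators.

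**Lemma 6.2.** Let $u$ and $\sigma$ be $m$-tame.

(a) We have $i[H,F]=\mathsf M(-i\nabla)F-\varepsilon(J,0)$, where each $J_j(x)$ has norm at most $Ca^{-K}$. For smooth $\psi:\mathbb T\to\mathbb R^3$,
$$\varepsilon^3(\psi,J)=W(\psi\cdot\nabla_pD)+\mathcal O(\varepsilon).$$

(b) We have
$$i[H,W(u)]=W(i[D,u])+\tfrac\varepsilon2\sum_jW(\{\partial_{p_j}D,\partial_{X_j}u\})+\varepsilon V(\sigma_u)+\mathcal O(\varepsilon^2).$$
The symbol $\sigma_u$ depends linearly on $u$. It is $m$-tame, and it is tame if $u$ is. For $e,e'\in\mathbb R^3$,
$$\sigma_u(X,p,0)\cdot(e,e')=e\cdot\nabla_pu+\tfrac12\sum_{j,l,r}\epsilon_{jlr}\{\partial_{p_j}u,\partial_{p_l}D\}\,e'_r.\tag{6.1}$$

(c) $i[H,V(\sigma)]=V(\mathcal L\sigma)+\mathcal O(\varepsilon)$.

The computation is in the Appendix.

**Lemma 6.3.** Let $w$ and $\sigma$ be tame, also with respect to $t$. There is an operator $\lambda=\mathcal O(\varepsilon)$ such that
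$$W(w)+V(\sigma)+\dot\lambda=W(w^d)+V(\chi_\kappa\sigma^d)+\mathcal O(\varepsilon).$$

*Proof.* Put $d_j(k)=(e^{iak_j}-1)/a$. Then $\omega=|d|$ and $|d(p+k)-d(p)|=\omega(k)$. Hence
$$|\omega(p+k)-\omega(p)|\le\omega(k)\le\omega(p+k)+\omega(p).$$
On the range $0\le z\le\sqrt{12}/a$ of $\omega$, the function $\sqrt{1+z^2}$ has slope at most $1-ca^2$ and exceeds $z+ca$. Therefore
$$|\langle p+k\rangle_a-\langle p\rangle_a|\le(1-ca^2)\,\omega(k),\qquad \langle p+k\rangle_a+\langle p\rangle_a\ge\omega(k)+ca.\tag{6.2}$$

The matrix $\mathsf M$ is skew-Hermitian. For $k\ne0$ we have $\mathsf M^2=-\omega^2(1-\mathsf P)$, where
$$\mathsf P(k)(e,e')=\omega^{-2}\big(d\,(\bar d\cdot e),\ \bar d\,(d\cdot e')\big)$$
is the longitudinal projector.

Let $\sigma_{ss'}=P_s(p+k)\sigma P_{s'}(p)$ and $\Delta_{ss'}=s\langle p+k\rangle_a-s'\langle p\rangle_a$. On this block $\mathcal L$ acts as right multiplication by $i\Delta_{ss'}+\mathsf M$. Define
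$$w'=\sum_s\frac{P_swP_{-s}}{2is\langle p\rangle_a},$$
$$\sigma'=\sum_{s\ne s'}\sigma_{ss'}(i\Delta_{ss'}+\mathsf M)^{-1}+(1-\chi_\kappa)\sum_s\sigma_{ss}(1-\mathsf P)\frac{i\Delta_{ss}-\mathsf M}{\omega^2-\Delta_{ss}^2}.$$
By (6.2) the inverse has norm at most $C/a$. The last denominator is at least $ca^2\kappa^2$ on the support of $1-\chi_\kappa$. Thus $w'$ and $\sigma'$ are $m$-tame, and
$$i[D,w']=w-w^d,\qquad \mathcal L\sigma'=\sigma-\chi_\kappa\sigma^d-(1-\chi_\kappa)\sigma^d\mathsf P.$$

In $V((1-\chi_\kappa)\sigma^d\mathsf P)$ the field occurs only through $\operatorname{div}^-E$ and $\operatorname{div}^+B$, with $m$-tame coefficients. The first has norm at most $C\varepsilon a^{-3}$ by (1.1), and the second vanishes. This term is therefore $\mathcal O(\varepsilon)$.

By Lemma 6.2, the operator $\lambda=-\varepsilon W(w')-\varepsilon V(\sigma')$ has the required properties. $\square$

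**Lemma 6.4.** For a tame pair $u$,
$$V(\chi_\kappa\sigma^d_{u^\sharp})\approx\varepsilon^3\sum_\xi n_\xi\;s(E_Q+v_a\times B_Q)\cdot\nabla_pu(\xi).$$

*Proof.* The left side is $V(\sigma^d_{u^\sharp})$ with $F$ replaced by $F^\kappa=\chi_\kappa(-i\nabla)F$. By Plancherel's theorem and the Poincaré inequality on cubes, the linear map
$$F\mapsto\big(F^\kappa(x+z)-F_{Q(x)}\big)_{x\in\Lambda}$$
has $\ell^2$ norm at most $C\kappa(|z|+\ell)$. Here $Q(x)$ is the cube containing $x$. The same bound holds for the vector valued function $x\mapsto F(x)\Psi$.

Since $\sigma^d_{u^\sharp}$ is tame and $\kappa\ell=1/\ell$, we may replace $F^\kappa(x+z)$ by $F_{Q(x)}$. The sum over $z$ then evaluates the symbol at $k=0$. Next apply the four steps of Lemma 2.3(a) in each cube, estimating the extra factor $F_Q$ by Cauchy–Schwarz.

It remains to find the band diagonal part of (6.1). The derivatives $\partial_jP_+=-\partial_jP_-$ are off-diagonal, so terms containing one of them drop out. Terms containing two are multiples of $\sum_{j,l}\epsilon_{jlr}\{\partial_jP_+,\partial_lP_+\}=0$. Since $v_a$ is odd, what is left is
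$$\big(s(e+v_a\times e')\cdot\nabla_pu_s\big)^\sharp.$$
The contribution of the sea is a Riemann sum for $\int_{\mathbb B}(e+v_a\times e')\cdot\nabla_pu_-\,d\mu=0$. It is therefore at most $Ca^{-K}\ell^{-1}|(e,e')|$, and we apply this with $(e,e')=F_Q$. $\square$

### 6.2 Correction of $\alpha$

Define $G(\xi)\in\mathbb R^6$ and $Z_Q$ by
$$G(\xi)\cdot(e,e')=s(e+v_a\times e')\cdot\nabla_pb^a(\xi),\qquad Z_Q=\ell^{-3}\sum_{\xi\in Q}G(\xi)n_\xi+(j(X_Q),0).$$

**Corollary 6.5.** There is an operator $\lambda$ with $|\langle\lambda\rangle_t|\le Ca$ such that, in integrated form,
$$\frac d{dt}\big(\alpha+\langle\lambda\rangle_t\big)=\varepsilon^3\sum_\xi r(\xi)\langle n_\xi\rangle_t+\operatorname{av}_Q\big\langle Z_Q\cdot(F_Q-\mathcal F(X_Q))\big\rangle_t+O(a).\tag{6.3}$$

*Proof.* The energy, the entropy and the integrals of $\Pi(h_s)$ are conserved. Up to a constant, $\alpha$ is therefore the expectation of
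$$R=N(b^a)-\varepsilon^3(\mathcal F,F)+\tfrac12\varepsilon^3\|\mathcal F\|_\Lambda^2.$$
By Taylor's formula and (1.4), we have $\partial_t\mathcal F=\varepsilon^{-1}\mathsf M(-i\nabla)\mathcal F-(j,0)+O(\varepsilon)$ on $\Lambda$. The operator $\mathsf M(-i\nabla)$ is antisymmetric, and $D$ commutes with $(b^a)^\sharp$. Lemma 6.2 gives
$$\dot R=N(\partial_tb^a)+W(w)+V(\sigma_{(b^a)^\sharp})+\varepsilon^3(j,E-\mathcal E)+\mathcal O(\varepsilon),$$
$$w=\tfrac12\sum_j\{\partial_{p_j}D,\partial_{X_j}(b^a)^\sharp\}+\mathcal E\cdot\nabla_pD.$$

Take $\lambda$ from Lemma 6.3. We have $w^d=g^\sharp$ with $g_s=v_a\cdot\nabla_Xb_s^a+s\,\mathcal E\cdot v_a$. The integral of $g_-$ vanishes, so $W(w^d)=N(g)$. Now apply Lemma 2.3(a), (c) and Lemma 6.4, and write $F_Q=\mathcal F(X_Q)+(F_Q-\mathcal F(X_Q))$. The terms without the last difference add up to $\varepsilon^3\sum_\xi r(\xi)n_\xi$. The others give the second term of (6.3). $\square$

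### 6.3 Proof of Theorem 4.3 (a) and (b)

By Lemmas 4.5(b) and 5.2, the first term in (6.3) is at most $Ca(1+\alpha_1)$ in absolute value.

Replacing $v_a,b^a$ by $v,b$ changes $G$ by at most $Ca\langle p\rangle$. Lemma 4.5(a), (c) and identity (3.2) thus give
$$\Big|\ell^{-3}\sum_{\xi\in Q}G(\xi)\bar n_\xi+(j(X_Q),0)\Big|\le Ca.$$
Since $|G|\le C\langle p\rangle^{-1}$, Lemma 5.2 yields $\langle|Z_Q|^2\rangle_t\le C(\alpha_Q+a^2)$. By Cauchy–Schwarz, the second term in (6.3) is at most $C(\alpha_1+\alpha_2+a^2)$ in absolute value.

Integrating and using Lemma 5.1, we obtain
$$\alpha(t)\le\alpha(0)+Ca+C\int_0^t\big(\alpha(t')+Ca\big)\,dt',$$
where the integrand is nonnegative. Gronwall's lemma proves (a). Lemma 5.1 then gives
$$\alpha_1+\alpha_2\le C(|\alpha(0)|+a).$$

By Lemmas 2.3(a) and 4.5(c), the first difference in (b) equals $\operatorname{av}_QY_Q$ with $g=u$, up to an error of mean square $O(a)$. Since $u$ has compact support, Lemma 5.2 bounds its mean square by $C(\alpha_1+a)$. By Lemma 2.3(c), the mean square of the second difference is at most $C(\alpha_2+a)$. This proves (b). $\square$

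## 7 Appendix

### 7.1 Proof of Lemma 6.2

For a path $\gamma$ from $x$ to $x'$ let $O_\gamma=U_\gamma c_x^*c_{x'}$, with arbitrary spinor indices. For every vector field $w$,
$$[(w,E),O_\gamma]=\varepsilon\Big(\int_\gamma w\Big)O_\gamma.\tag{7.1}$$
For divergence free $w$ this is the definition of $E^\perp$. For $w=\nabla^+\varphi$ it follows from (1.1), since $(w,E)$ equals $-\varepsilon\sum_x\varphi(x)c_x^*c_x$ plus a function of the total particle number. Moreover $B$ commutes with $O_\gamma$, the components of $E$ commute, and $[(w,E),B]=i\operatorname{curl}^+w$.

(a) These relations give the equation for $F$. The operator $(w,J)$ arises from $\varepsilon^{-3}W(D)$ by multiplying the term of each path by $i\int_\gamma w$. The weighted summability of $\hat D$ bounds $J_j(x)$. For a path from $x$ to $x+y$ in (1.2),
$$\int_\gamma\psi=y\cdot\psi(\varepsilon x+\varepsilon y/2)+O(\varepsilon|y|^2).$$
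This gives the formula for $(\psi,J)$.

For (b) and (c) we need two expansions. If $\gamma$ has $n$ links, (7.1) gives
$$i\big[\tfrac12\|E\|_\Lambda^2,O_\gamma\big]=i\varepsilon\,O_\gamma\int_\gamma E+O(\varepsilon^2n^2/a)\,O_\gamma.\tag{7.2}$$
The same holds with $\int_\gamma E$ on the left of $O_\gamma$.

Next apply (2.2) to the four paths in $U_{x,y}U_{x+y,y'}$ and the two in $U_{x,y+y'}$, and average. This gives
$$U_{x,y}U_{x+y,y'}=\big(1-i\varepsilon\phi_{y,y'}(x)\big)U_{x,y+y'}+R_{y,y'}(x).\tag{7.3}$$
Here $\phi_{y,y'}$ is the mean flux, and $|R_{y,y'}|$ is at most $C\varepsilon^2$ times the sum of the squared fluxes between these paths. If $B$ is replaced by a constant vector $e'$, then
$$\phi_{y,y'}=\tfrac12e'\cdot(y\times y').$$
Indeed, the two paths defining $U_{x,y}$ enclose opposite vector areas with the straight segment, so only the triangle remains.

All remainders below contain at most two fields. Cauchy–Schwarz bounds their forms by sums of $\|\Psi\|^2$ and $\|F_j(x+z)\Psi\|^2$, with coefficients polynomial in $1/a$ and the path lengths. Summing over $x$, and then using the weighted summability of the Fourier coefficients, gives (2.1).

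(b) Put $X=\varepsilon x+\varepsilon(y+y')/2$. The fermionic part of $H$ contributes
$$i\varepsilon^3\sum_{x,y,y'}U_{x,y}U_{x+y,y'}\,c_x^*\Big[\hat D(y)\hat u(X+\tfrac\varepsilon2y,y')-\hat u(X-\tfrac\varepsilon2y',y)\hat D(y')\Big]c_{x+y+y'}.$$
Insert (7.3) and expand $\hat u$ at $X$. Multiplication of a Fourier coefficient by $iy$ corresponds to $\nabla_p$. Order zero gives $W(i[D,u])$, and the Taylor term gives the anticommutator in (b).

The flux term has the form $\varepsilon V(\cdot)$, once the slow variable is moved from $X$ to $\varepsilon x$ at a cost $\mathcal O(\varepsilon^2)$. Setting $k=0$ in its symbol amounts to taking $B$ constant. This gives the magnetic part of (6.1).

The electric energy contributes (7.2). By (2.2) we may replace $U_\gamma$ there by $U_{x,y}$, at a cost $\mathcal O(\varepsilon^2)$. For a constant field $e$ we have $\int_\gamma e=y\cdot e$, which gives the electric part of (6.1).

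The weighted $\ell^1$ norms of $\hat\sigma_u$ are bounded by a power of $1/a$ times such norms of $\hat u$ and $\hat D$. The tameness assertions follow.

(c) Each summand of $V(\sigma)$ has the form $O_\gamma F(x+z)$, and we use the Leibniz rule. By (a), the commutator with the field gives $V(\sigma\mathsf M)+\mathcal O(\varepsilon)$. By (7.2), with the electric field on the left, the commutator of the electric energy with $O_\gamma$ contributes $\mathcal O(\varepsilon)$.

In the fermionic commutator we keep order zero of (7.3) and of the slow variable. Multiplication by $\hat D(y')$ on the right changes $(y,z)$ into $(y+y',z)$. Multiplication on the left moves the base point and changes $(y,z)$ into $(y+y',z+y')$. These two terms give $-i\sigma D(p)$ and $iD(p+k)\sigma$. $\square$

### 7.2 Proof of Theorem 4.3 (c)

We take a product state in the factorization of Lemma 2.3(b).

- The fermionic state is diagonal in the occupation basis, with independent $n_\xi$ of means $\bar n_\xi$.
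- The transverse modes with $k\ne0$ are in the Gibbs state at temperature $\theta$ of their part of $\frac12\|(\tilde E,B)-\mathcal F(0)\|_\Lambda^2$. For $\theta=0$ we take the ground state.
- The three constant modes are in a standard coherent state, centered at $A=0$ and at the constant part of $\mathcal E(0)$.

This state is pure if $\theta=0$.

We estimate the remaining components of $F-\mathcal F$. The constant and longitudinal parts of $\mathcal B$ on $\Lambda$ have mean square $O(\varepsilon^2)$, because $\int\mathcal B=0$ and $\operatorname{div}\mathcal B=0$. For the electric field, (1.1) and (1.4) give
$$g:=\varepsilon^{-1}\operatorname{div}^-(E-\mathcal E)=\rho-\bar\rho-\varrho+{\textstyle\int}\varrho+O(\varepsilon).$$
The values of $g$ commute, so we may treat them as numbers. Let $g'$ consist of their means over the cubes. The Poincaré inequalities on the torus and on the cubes give
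$$\|(E-\mathcal E)^\parallel\|_\Lambda=\varepsilon\|(-\Delta)^{-1/2}g\|_\Lambda\le C\|g'\|_\Lambda+C\varepsilon\ell\|g\|_\Lambda.$$

The mean of $\rho$ over $Q$ is exactly $\ell^{-3}\sum_{\xi\in Q}s\,n_\xi$. By Lemma 4.5(c) its expectation is within $Ca$ of $\varrho$ on that cube. By independence its variance is at most $C\ell^{-3}$. Since $|g|\le Ca^{-3}$, we obtain for large $\beta$
$$\varepsilon^3\big\langle\|(E-\mathcal E)^\parallel\|_\Lambda^2\big\rangle_0\le Ca^2.$$

Each oscillator has mean energy at most $\omega/2+\theta\le C/a$. The nonconstant part of $A$ has norm at most $C\varepsilon^{-1}\|B\|_\Lambda$. Hence (4.1) holds.

Finally, in this state $\alpha_1=0$, the entropy is additive, and the oscillators have free energy exactly $\Omega$. The constant modes contribute $O(\varepsilon^3)$ to $\alpha(0)$. Lemmas 2.3(a), (b) and 4.5(c) now give $|\alpha(0)|\le Ca$. $\square$
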